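\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Local optimality of the honeycomb]{Optimal partitions for Dirichlet eigenvalues:\\ local optimality of the honeycomb}
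\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Caffarelli and Lin conjectured that the honeycomb minimizes the average first Dirichlet eigenvalue among partitions of the plane into cells of given mean area. In this paper we settle the local form of this conjecture. We show that: (1) the second variation at the honeycomb is coercive modulo translations, uniformly in the period; (2) the honeycomb is a Courant-sharp nodal partition of the associated Aharonov--Bohm operator; (3) the honeycomb is the strict minimizer among all periodic partitions whose cells are close in measure to those of a slightly deformed honeycomb. The size of this neighborhood does not depend on the number of cells, and the competitors need not be convex or regular. The proofs are not computer-assisted. The global conjecture is not proved here.
\end{abstract}

\maketitle

\section{Introduction}

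A \emph{spectral optimal partition} of a bounded open set $\Omega\subset\bR^2$ is a family of $N$ disjoint open subsets whose first Dirichlet eigenvalues are as small as possible. The two usual criteria are
$$
\ell_N(\Omega):=\inf_{D_1,\dots,D_N}\frac1N\sum_{i=1}^N\lambda_1(D_i),\qquad L_N(\Omega):=\inf_{D_1,\dots,D_N}\max_{i}\lambda_1(D_i).
$$
Such partitions describe the segregation of strongly competing species, and they generalize the nodal partitions of eigenfunctions. We refer to \cite{CTV,CL,HHT} for existence and regularity.

Let $H$ be the open regular hexagon with unit side centered at the origin, and set $\lambda:=\lambda_1(H)$. The conjecture of Caffarelli and Lin \cite{CL} is that
\begin{equation}\label{conj}
\lim_{N\to\infty}\frac{|\Omega|\,\ell_N(\Omega)}{N}=|H|\,\lambda .
\end{equation}
The same statement for $L_N$, which is weaker, is known as the hexagonal conjecture \cite{HHT,BHV}. Both are supported by numerical experiments \cite{BBO,BHV,BL}. The upper bound in \eqref{conj} is obtained by tiling. The Faber--Krahn inequality gives a lower bound with the disk in place of the hexagon, and very small improvements of bounds of this type are due to Bourgain \cite{Bou} and Steinerberger \cite{St}. For convex cells, \eqref{conj} was reduced in \cite{BFVV} to Faber--Krahn inequalities for polygons. The analogous problems for the perimeter and for the Cheeger constant are solved in \cite{Ha} and \cite{BF}.

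A more basic question is whether the honeycomb can be improved by \emph{small} perturbations involving arbitrarily many cells. To the best of our knowledge this has remained open, even at the level of the second variation. We prove that it cannot.

\subsection{A perturbative approach}

Our strategy comes from the work of Caglioti, Golse and Iacobelli \cite{CGI} on the quantization of measures. They describe a configuration of points as the image of the hexagonal lattice under a map with gradient close to the identity, and split the energy into contributions of right triangles. The resulting energy density is not convex. It becomes uniformly convex near the identity once two null Lagrangians, the trace and the determinant, have been subtracted, and this gives the local optimality of the lattice for the continuum limit. Related results for the three-dimensional quantization problem have been obtained in \cite{AI,LX}.

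We follow the same plan for eigenvalues: deform the lattice, cut it into right triangles, and redistribute the energy by terms of zero total sum. There are two additional difficulties. A Voronoi cell depends on finitely many parameters, while here the whole boundary of each cell is free. Moreover, the energy of \cite{CGI} is given by a formula, while the eigenfunction of the hexagon is not explicit.

\subsection{Stability of spectral partitions}

Bogosel and Bucur \cite{BB} proved, by validated computation, that $H$ is a local minimizer of $\lambda_1$ among hexagons of given area with straight sides. This does not extend to curved cells, since $H$ is not a critical shape: it is only the tiling as a whole that is critical.

The closest earlier works are general stability criteria. The Morse index of a critical equipartition was identified with a nodal deficiency in \cite{BKS}, and with the index of a Dirichlet-to-Neumann map in \cite{BCCM1}. Partitions with triple points are treated in \cite{BCCM2}. The relevant operator is then an Aharonov--Bohm Hamiltonian with half-integer flux at the triple points \cite{HH}, also called the partition Laplacian. If the partition is Courant-sharp for this operator, it is minimal in a topologically defined class \cite{BCCM3}. These criteria reduce stability to an eigenvalue count. For the honeycomb we carry out this count on every torus. We also treat the sum of the eigenvalues, and obtain a nonlinear estimate which is uniform in $N$.

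\subsection{The periodic problem: setting and main results}

Let $\Lambda=\{x_i\}$ be the lattice such that the hexagons $H_i:=x_i+H$ tile the plane. Let $u>0$ be the first eigenfunction of $H$, with $\|u\|_{L^2}=1$, and set $u_i:=u(\cdot-x_i)$ and $\bu:=(u_i)$. We fix a sublattice $\Gamma\subset\Lambda$ of index $N$. Sums over cells $i$, edges $e=ij$ and vertices $v$ always run over one period. The constants $c,C>0$ never depend on $\Gamma$.

For a $\Gamma$-periodic family $W=(W_i)$ with $W_i\in H^1(H_i)$, set
$$
\|W\|^2:=\sum_i\|W_i\|_{H^1(H_i)}^2,\qquad Q(W):=\sum_i\int_{H_i}\big(|\nabla W_i|^2-\lambda W_i^2\big).
$$
We call $W$ a \emph{section} if
$$
W_i+W_j=0\quad\hbox{on every edge }e=ij .
$$
Near a point of the edge $ij$, the pair $(W_i,-W_j)$ is then a single $H^1$ function. Thus $W$ is a section of a flat real line bundle over the torus $\bR^2/\Gamma$ minus the $2N$ vertices.

If the edges are moved with some normal velocity, the shape derivatives of the normalized eigenfunctions form a section with $\int_{H_i}W_iu_i=0$, and $2Q(W)$ is the second variation of $\sum_i\lambda_1$. Translations correspond to $W=-t\cdot\nabla\bu$ with $t\in\bR^2$. Our first result says that these are the only degenerate directions.

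\begin{thm}\label{T1}
There exist $c,C>0$ with the following property. For every $\Gamma$ and every section $W$, there is a $\Gamma$-periodic family of vectors $t_i\in\bR^2$ such that
$$
Q(W)+C\sum_i\Big(\int_{H_i}W_iu_i\Big)^2\ge c\sum_i\|W_i+t_i\cdot\nabla u_i\|^2_{H^1(H_i)}+c\sum_{e=ij}|t_i-t_j|^2 .
$$
\end{thm}

Theorem \ref{T1} is proved in sections \ref{S2} and \ref{S3}.

\smallskip
The Dirichlet form on the space of sections defines the partition Laplacian of the honeycomb. Let $\mu_1\le\mu_2\le\dots$ be its eigenvalues. The section $\bu$ is an eigenfunction with $N$ nodal domains. Our second result shows that it is Courant-sharp, and it involves no smallness assumption.

\begin{thm}\label{T2}
For every $\Gamma$ of index $N\ge2$,
$$
\mu_{N-1}<\mu_N=\mu_{N+1}=\mu_{N+2}=\lambda<\mu_{N+3}.
$$
Consequently, if $D_1,\dots,D_N$ are disjoint simply connected open subsets of $\bR^2/\Gamma$ which contain no vertex of the honeycomb, then $\max_i\lambda_1(D_i)\ge\lambda$.
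\end{thm}

The short proof is in section \ref{S4}.

\smallskip
We now come to the nonlinear problem. Assume that $\Gamma$ contains none of the six shortest vectors of $\Lambda$, so that no hexagon is adjacent to itself in $\bR^2/\Gamma$. (Some condition of this kind is needed: for $N=1$ the whole torus has eigenvalue $0$.) Let $A\in SL_2(\bR)$, and let $D_1,\dots,D_N$ be nonempty disjoint open subsets of the torus $\bT:=\bR^2/A\Gamma$, which has area $N|H|$. We assume that there is a Lipschitz map $\Phi:\bR^2\to\bR^2$ such that:

\smallskip
\noindent
(a) $\Phi(x+\gamma)=\Phi(x)+A\gamma$ for all $x\in\bR^2$ and $\gamma\in\Gamma$;

\noindent
(b) $\|\nabla\Phi-I\|_{L^\infty}\le\eta$;

\noindent
(c) $|D_i\setminus\Phi(H_i)|\le\eta$ for every $i$.

\smallskip
\noindent
Let $v_i\ge0$ be a normalized first eigenfunction of $D_i$. Our main result is the following.

\begin{thm}\label{T3}
There exist $\eta,c>0$, independent of $\Gamma$, such that (a--c) imply
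$$
\frac1N\sum_{i=1}^N\lambda_1(D_i)\ge\lambda .
$$
More precisely, there are a rotation $R$ and points $y_i\in\bR^2$, with $y_i-Ax_i$ periodic, such that
\begin{multline*}
\sum_i\lambda_1(D_i)-N\lambda\ge c\sum_i\big\|v_i-u(R^{-1}(\cdot-y_i))\big\|_{L^2(\bT)}^2\\
+c\sum_{e=ij}|y_i-y_j-R(x_i-x_j)|^2 .
\end{multline*}
In particular, equality holds only if the $D_i$ form a regular honeycomb, up to null sets.
\end{thm}

Theorem \ref{T3} is proved in sections \ref{S5} and \ref{S6}. It implies the same lower bound for $\max_i\lambda_1(D_i)$.

\smallskip
Assumptions (a--b) are modeled on those of \cite{CGI}, and they allow the cells to travel arbitrarily far from their original positions. Assumption (c) allows in addition any change of shape or topology that is small in measure. Partitions with cells far from regular hexagons, such as pentagons and heptagons, are not covered, so \eqref{conj} itself is not proved here. What Theorem \ref{T3} shows is that no periodic counterexample can be found near the honeycomb.

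\section{The contribution of a single triangle}\label{S2}

We use the following standard properties of $u$. It has the symmetries of $H$. It is smooth on $\overline H$ away from the vertices, and $|\nabla u|>0$ on the open edges. If $\rho$ denotes the distance to the nearest vertex, then
\begin{equation}\label{corner}
|\nabla^ku|\le C\rho^{3/2-k},\qquad k=0,1,2
\end{equation}
(see \cite{Gr}), so that $u\in H^2(H)$ and $\nabla u$ is bounded. Comparison with the inscribed disk gives
\begin{equation}\label{lam}
\lambda\le\tfrac43j_{0,1}^2<7.72 .
\end{equation}

Orient $H$ so that it is the union of twelve reflected copies of the right triangle $T$ with vertices
$$
O=(0,0),\qquad M=(\tfrac{\sqrt3}2,0),\qquad P=(\tfrac{\sqrt3}2,\tfrac12).
$$
We call $OP$ the \emph{spoke}, $OM$ the \emph{apothem} and $MP$ the \emph{rim}. The last two are the \emph{legs}. Set
$$
q(F):=\int_T\big(|\nabla F|^2-\lambda F^2\big),\qquad \cZ:=\{F\in H^1(T):F=0\hbox{ on the spoke}\}.
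$$
A quadratic form and the associated bilinear form are denoted by the same letter.

Reflecting $T$ across its legs gives a rhombus contained in a strip of width $\sqrt3/2$. Hence
\begin{equation}\label{Zcoer}
\int_T|\nabla F|^2\ge\tfrac{4\pi^2}3\int_TF^2\qquad\hbox{for }F\in\cZ,
\end{equation}
and $q$ is coercive on $\cZ$ by \eqref{lam}. It is also coercive on the functions which vanish on both legs. Indeed, such a function extends by even reflections to an element of $H^1_0(H)$ orthogonal to no particular mode but vanishing on the apothems, where $u>0$; so $q>0$ on this space, and coercivity follows by compactness.

\begin{lem}\label{Lrad}
For all $S\in H^1(T)$ one has $q(S)+C(\int_TSu)^2\ge c\|S\|_{H^1(T)}^2$.
\end{lem}

\begin{proof}
It suffices to prove coercivity when $\int_TSu=0$. The first nonzero Neumann eigenvalue of the equilateral triangle with unit side is $\mu=16\pi^2/9$ (Lam\'e; see \cite{LS}). By even reflection across the apothem, $\int_T|\nabla F|^2\ge\mu\int_T(F-\bar F)^2$, where $\bar F$ is the mean of $F$. Let $\alpha$ be the angle between $u$ and the constants in $L^2(T)$. Taking $F=u$ gives $\mu\sin^2\alpha\le\lambda$. If $S$ is orthogonal to $u$, then
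$$
\int_T|\nabla S|^2\ge\mu\cos^2\alpha\int_TS^2\ge(\mu-\lambda)\int_TS^2,
$$
and $\mu-\lambda>\lambda$ by \eqref{lam}.
\end{proof}

Let $\cH$ be the space of traces on the spoke of functions in $H^1(T)$ that vanish on both legs. For $\varphi\in\cH$ we minimize $q(F)$ among the functions with trace $\varphi$ on the spoke, under four sets of conditions:
$$
\begin{array}{lcc}
\hbox{condition on }F&\hbox{minimum}&\hbox{minimizer}\\[2pt]
\hbox{none}&\fn(\varphi)&E_n\varphi\\
F=0\hbox{ on the apothem}&\fa(\varphi)&E_a\varphi\\
F=0\hbox{ on the rim}&\fr(\varphi)&E_r\varphi\\
F=0\hbox{ on both legs}&\fb(\varphi)&E_b\varphi
\end{array}
$$
By \eqref{Zcoer} the minimizers exist and are unique. Each one is $q$-orthogonal to the elements of $\cZ$ satisfying the same condition. The form $\fb$ makes $\cH$ a Hilbert space, the four extension operators are bounded from $\cH$ to $H^1(T)$, and
$$
\fn\le\fa\le\fb,\qquad\fn\le\fr\le\fb .
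$$
The form $\fn$ is weakly lower semicontinuous on $\cH$. Since $q(|F|)=q(F)$, nonnegative traces have nonnegative extensions, and $\fb(|\varphi|)\le\fb(\varphi)$.

Translation invariance gives an exact relation between $\fn$ and $\fb$. Set
$$
A_0:=-\partial_1u,\qquad B_0:=-\sqrt3\,\partial_2u\qquad\hbox{on }T .
$$
Both are nonnegative, because $H$, and hence $u$, is Steiner symmetric with respect to both coordinate axes. The function $B_0$ vanishes on both legs, while $A_0$ vanishes identically on neither. By symmetry $\nabla u$ is tangent to the spoke, so $A_0$ and $B_0$ have the same trace $f\in\cH$.

\begin{lem}\label{Lh}
One has $E_nf=A_0$ and $E_bf=B_0$. The form $\fh:=3\fn+\fb$ is nonnegative, its kernel is $\bR f$, and
$$
\fh(\varphi)\ge c\Dist_{\cH}(\varphi,\bR f)^2 .
$$
Moreover, $\fh+\fa-\fn$ is coercive on $\cH$.
\end{lem}

\begin{proof}
Both $A_0$ and $B_0$ solve $\Delta F+\lambda F=0$. The normal derivative of $A_0$ vanishes on the apothem by symmetry, and on the rim because $\partial_1^2u=-\lambda u-\partial_2^2u=0$ there. On the spoke the outer normal is $n=(-\frac12,\frac{\sqrt3}2)$, and the mixed normal-tangential derivative of $u$ vanishes. Hence
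$$
\partial_nA_0=\tfrac12\partial_n^2u,\qquad\partial_nB_0=-\tfrac32\partial_n^2u .
$$
Consider the space of pairs $(F,G)\in H^1(T)^2$ with $F=G$ on the spoke and $G=0$ on the legs. By Green's formula,
$$
3q(A_0,F)+q(B_0,G)=0
$$
for pairs which vanish near $P$, and then for all pairs by density. This identifies $E_nf$ and $E_bf$. It also says that $(A_0,B_0)$ is an eigenfunction, with eigenvalue $\lambda$, of the form $\int_T(3|\nabla F|^2+|\nabla G|^2)$ relative to $\int_T(3F^2+G^2)$.

If $(F,G)$ is a ground state of this problem, so is $(|F|,|G|)$. By the strong maximum principle, each component is either identically zero or nowhere zero inside $T$. If one component is zero, the other belongs to $\cZ$, and the lowest eigenvalue is at least $4\pi^2/3>\lambda$, which is impossible. So the ground state is simple and can be taken positive. It is not orthogonal to $(A_0,B_0)$, hence it is a multiple of $(A_0,B_0)$. Thus $\fh\ge0$, with kernel $\bR f$.

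Suppose that $\varphi_k\perp f$, $\fb(\varphi_k)=1$ and $\fh(\varphi_k)\to0$. By lower semicontinuity $\varphi_k\rightharpoonup0$. Then $\liminf\fn(\varphi_k)\ge0$, so $\liminf\fh(\varphi_k)\ge1$, a contradiction. Finally, $\fa-\fn\ge0$ and $(\fa-\fn)(f)>0$, since $E_nf$ does not vanish on the apothem. This gives the last assertion.
\end{proof}

The next inequality replaces the explicit computation of the Hessian in \cite{CGI}. For nonnegative traces, its proof is the classical argument for the strong subadditivity of capacity.

\begin{lem}\label{Lkey}
The form $\fy:=3\fa+3\fr-2\fb$ satisfies $\fy\ge c\,\fb$ on $\cH$.
\end{lem}

\begin{proof}
Let first $\varphi\ge0$, and set $F_1=E_a\varphi$, $F_2=E_r\varphi$. The functions $\min(F_1,F_2)$ and $\max(F_1,F_2)$ have trace $\varphi$, and the former vanishes on both legs. Therefore
\begin{equation}\label{submod}
\fa(\varphi)+\fr(\varphi)=q(\min(F_1,F_2))+q(\max(F_1,F_2))\ge\fb(\varphi)+\fn(\varphi),
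\end{equation}
that is, $\fy(\varphi)\ge\fh(\varphi)$.

For $\varphi=f$ this inequality is strict. Otherwise $\min(F_1,F_2)=B_0$ and $\max(F_1,F_2)=A_0$, so by analyticity $F_1\equiv A_0$ or $F_1\equiv B_0$. The first case is excluded because $F_1=0$ on the apothem. The second is excluded because $F_1=\max(F_1,F_2)=A_0$ on the rim. Hence $\fy(f)>0$.

Next we claim that
\begin{equation}\label{cross}
\fa(\varphi,\psi)\le\fb(\varphi,\psi),\qquad\fr(\varphi,\psi)\le\fb(\varphi,\psi)\qquad\hbox{if }\varphi,\psi\ge0 .
\end{equation}
Set $U=E_b\varphi\ge0$ and $Z=E_a\psi-E_b\psi\in\cZ$. The function $Z$ solves $\Delta Z+\lambda Z=0$ and is nonnegative on $\partial T$. Testing with $Z^-\in H^1_0(T)$ gives $Z\ge0$. For $s>0$, the function $(U-sZ)^+$ is a competitor for $\fb(\varphi)$, and $(U-sZ)^-\in\cZ$. Thus
$$
q(U-sZ)=q((U-sZ)^+)+q((U-sZ)^-)\ge q(U),
$$
and letting $s\to0$ we find $q(U,Z)\le0$. Since $E_a\varphi-U$ is $q$-orthogonal to $E_a\psi$,
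$$
\fa(\varphi,\psi)=q(U,E_a\psi)=\fb(\varphi,\psi)+q(U,Z)\le\fb(\varphi,\psi).
$$
The proof for $\fr$ is the same.

Now let $\varphi\in\cH$ be arbitrary. By \eqref{cross}, $\fy(\varphi^+,\varphi^-)\le4\fb(\varphi^+,\varphi^-)$. It follows that
\begin{equation}\label{abs}
\fy(\varphi)\ge\fy(|\varphi|)+4\big(\fb(\varphi)-\fb(|\varphi|)\big)\ge\fy(|\varphi|)\ge\fh(|\varphi|)\ge0 .
\end{equation}
Suppose that $\fb(\varphi_k)=1$ and $\fy(\varphi_k)\to0$. By \eqref{abs}, $\fb(|\varphi_k|)\to1$, $\fh(|\varphi_k|)\to0$ and $\fy(|\varphi_k|)\to0$. By Lemma \ref{Lh}, a subsequence of $|\varphi_k|$ converges in $\cH$ to a nonzero multiple of $f$. This contradicts $\fy(f)>0$.
\end{proof}

Since $(\fr-\fn)-(\fb-\fa)+\frac13\fh=\frac13\fy$ and all these forms are bounded, we can fix $\theta\in(0,1)$ such that
\begin{equation}\label{key}
(1-\theta)(\fr-\fn)\ge(\fb-\fa)-\tfrac{1-\theta}3\,\fh .
\end{equation}

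\section{The second variation at the honeycomb}\label{S3}

In this section we prove Theorem \ref{T1}. Points have zero capacity, and the truncation of a section at levels $\pm k$ is a section. Hence the sections that vanish near all centers and all vertices are dense, and we may assume that $W$ is of this kind. All the traces on spokes below then belong to $\cH$.

\smallskip
\noindent
{\it Step 1: Decomposition into triangles.}

Write $W_i=W_i^0+W_i'$, where $W_i^0$ is the average of $W_i$ over the twelve symmetries of $H_i$. Then $Q(W)=Q(W^0)+Q(W')$. Each choice of a cell $i$, an edge $e$ of $H_i$ and an endpoint $v$ of $e$ determines a triangle, which we identify isometrically with $T$. On the twelve triangles of $H_i$, the function $W_i^0$ is the same element $S_i$ of $H^1(T)$. By Lemma \ref{Lrad},
\begin{equation}\label{radial}
Q(W^0)+C\sum_i\Big(\int_{H_i}W_iu_i\Big)^2\ge c\sum_i\|S_i\|^2_{H^1(T)} .
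\end{equation}

Let $W'_{i,e,v}\in H^1(T)$ be the restrictions of $W'_i$, and let $\varphi_{i,v}$ be the trace of $W_i'$ on the spoke joining $x_i$ to $v$. Then $\sum_v\varphi_{i,v}=0$ for each $i$. Order the endpoints $v,v'$ of each edge once and for all, and set
$$
F^\pm_{i,e}:=\tfrac12(W'_{i,e,v}\pm W'_{i,e,v'}),\quad p_{i,e}:=\tfrac12(\varphi_{i,v}+\varphi_{i,v'}),\quad m_{i,e}:=\tfrac12(\varphi_{i,v}-\varphi_{i,v'}).
$$
The traces of $F^+_{i,e}$ and $F^-_{i,e}$ on the spoke are $p_{i,e}$ and $m_{i,e}$, and $F^-_{i,e}$ vanishes on the apothem. Moreover
$$
Q(W')=2\sum_{i,e}\big(q(F^+_{i,e})+q(F^-_{i,e})\big),
$$
where the sum is over incident pairs. When the edge $e=ij$ is understood we drop the index $e$. The condition that $W$ is a section reads
\begin{equation}\label{match}
F_i^-+F_j^-=0,\qquad F_i^++F_j^++S_i+S_j=0\qquad\hbox{on the rim.}
\end{equation}

\smallskip
\noindent
{\it Step 2: The conditions on the edges.}

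By \eqref{match}, $F_i^-+F_j^-$ vanishes on both legs. Define the elements of $\cZ$
$$
Y_e:=F_i^-+F_j^--E_b(m_i+m_j),\qquad Y_e':=F_i^--F_j^--E_a(m_i-m_j).
$$
By orthogonality and the parallelogram law,
\begin{equation}\label{odd}
2q(F_i^-)+2q(F_j^-)=2\fa(m_i)+2\fa(m_j)+(\fb-\fa)(m_i+m_j)+q(Y_e)+q(Y_e').
\end{equation}

For the even parts set $Z_{i,e}:=F^+_{i,e}-E_np_{i,e}\in\cZ$, so that
\begin{equation}\label{even0}
q(F^+_{i,e})=\fn(p_{i,e})+q(Z_{i,e}).
\end{equation}
We must eliminate $S_i+S_j$ from \eqref{match}. In the Euclidean space of periodic real functions on the edges, let $\Pi$ be the orthogonal projection whose kernel consists of the functions $(s_i+s_j)_{e=ij}$ with $s$ periodic. The matrix $\Pi$ acts on edge functions with values in any vector space. It does not increase $\sum_e\fk(\cdot)$ for any nonnegative quadratic form $\fk$. Set
$$
\xi:=\Pi\big((p_i+p_j)_{e}\big).
$$
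Applying $\Pi$ to \eqref{match}, we see that $E_n\xi_e+\big(\Pi(Z_i+Z_j)\big)_e$ vanishes on the rim. Its trace on the spoke is $\xi_e$. Therefore
\begin{equation}\label{even}
\sum_e(\fr-\fn)(\xi_e)\le\sum_eq(Z_i+Z_j)\le2\sum_{i,e}q(Z_{i,e}).
\end{equation}
In the same way,
\begin{equation}\label{hxi}
\sum_e\fh(\xi_e)\le2\sum_{i,e}\fh(p_{i,e}).
\end{equation}

\smallskip
\noindent
{\it Step 3: Convexification at the vertices.}

We now regroup around the vertices the terms which couple two cells. This is our discrete counterpart of subtracting a null Lagrangian. By definition of $\Pi$, there are $s_i\in\cH$ with $\xi_e=p_i+p_j+s_i+s_j$. Set $\psi_{i,v}:=\varphi_{i,v}+s_i$. Then
$$
\xi_e+(m_i+m_j)=\psi_{i,v}+\psi_{j,v},\qquad\xi_e-(m_i+m_j)=\psi_{i,v'}+\psi_{j,v'} .
$$
Let $\fk:=\fb-\fa\ge0$. For the three cells meeting at a vertex we use the identity
$$
\fk(\psi_1+\psi_2)+\fk(\psi_2+\psi_3)+\fk(\psi_3+\psi_1)=\fk(\psi_1)+\fk(\psi_2)+\fk(\psi_3)+\fk(\psi_1+\psi_2+\psi_3).
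$$
Since $\sum_v\varphi_{i,v}=0$, it gives
\begin{equation}\label{vertex}
\sum_e\big(\fk(\xi_e)+\fk(m_i+m_j)\big)\ge\tfrac12\sum_{i,v}\fk(\psi_{i,v})\ge\tfrac12\sum_{i,v}\fk(\varphi_{i,v}).
\end{equation}

We add up \eqref{odd} and \eqref{even0}, and bound $2(1-\theta)\sum q(Z_{i,e})$ from below by \eqref{even} and \eqref{key}. Using then \eqref{hxi} and \eqref{vertex}, we arrive at
\begin{equation}\label{decoupled}
Q(W')\ge2\theta\sum_{i,e}q(Z_{i,e})+\sum_e\big(q(Y_e)+q(Y'_e)\big)+\sum_iG_i,
\end{equation}
where
$$
G_i:=\sum_e\Big(2\fn(p_{i,e})+2\fa(m_{i,e})-\tfrac{2(1-\theta)}3\fh(p_{i,e})\Big)+\tfrac12\sum_v(\fb-\fa)(\varphi_{i,v}).
$$
The quantity $G_i$ involves only the cell $i$.

\smallskip
\noindent
{\it Step 4: Positivity on each cell.}

Expand $v\mapsto\varphi_{i,v}$ in real Fourier modes on the cycle of length six:
$$
\varphi_{i,v}=\varphi^{(1)}_{i,v}+\varphi^{(2)}_{i,v}+\varphi^{(3)}_{i,v},
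$$
where $\varphi^{(k)}$ has frequencies $\pm k$. There is no constant mode. Passing from $\varphi$ to $p$ or to $m$ multiplies the energy of mode $k$ by $c_k:=\cos^2(k\pi/6)$ or by $1-c_k$, respectively. Since
$$
2c_k\fn+2(1-c_k)\fa+\tfrac12(\fb-\fa)=\tfrac12\fh+(\tfrac32-2c_k)(\fa-\fn)
$$
and $(c_1,c_2,c_3)=(\frac34,\frac14,0)$, we find
$$
G_i=\sum_v\Big[\tfrac\theta2\fh\big(\varphi^{(1)}_{i,v}\big)+\big(\tfrac{2+\theta}6\fh+\fa-\fn\big)\big(\varphi^{(2)}_{i,v}\big)+\big(\tfrac12\fh+\tfrac32(\fa-\fn)\big)\big(\varphi^{(3)}_{i,v}\big)\Big].
$$
By Lemma \ref{Lh}, there is $t_i\in\bR^2$ such that
\begin{equation}\label{Gi}
G_i\ge c\sum_v\fb\Big(\varphi_{i,v}-\tfrac2{\sqrt3}\,\big(t_i\cdot(v-x_i)\big)f\Big).
\end{equation}

\smallskip
\noindent
{\it Step 5: Conclusion.}

Call a family \emph{controlled} if the sum of the squares of its norms is at most a constant times the left hand side of the inequality in Theorem \ref{T1}. By \eqref{radial}, \eqref{decoupled} and \eqref{Gi}, the families $S$, $Z$, $Y$, $Y'$ are controlled in $H^1(T)$, and the differences in \eqref{Gi} are controlled in $\cH$.

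Let $\nu$ be the outer normal to $H_i$ on $e$, and let $\tau$ be the unit vector from $v'$ to $v$. The even and odd parts of $-t_i\cdot\nabla u_i$ at the edge $e$ are
$$
(t_i\cdot\nu)A_0\qquad\hbox{and}\qquad\tfrac1{\sqrt3}(t_i\cdot\tau)B_0 .
$$
By \eqref{Gi}, $p_{i,e}-(t_i\cdot\nu)f$ and $m_{i,e}-\frac1{\sqrt3}(t_i\cdot\tau)f$ are controlled. Since $E_nf=A_0$, it follows that $F^+_{i,e}-(t_i\cdot\nu)A_0$ is controlled. As $A_0\neq0$ on the rim, \eqref{match} shows that $(t_i-t_j)\cdot\nu$ is controlled.

Let $X$ be the periodic piecewise affine interpolation of $(t_i)$ on the equilateral triangles of $\Lambda$. On each triangle, the three numbers $(t_i-t_j)\cdot\nu$ determine the symmetric part $\nabla^sX$ of $\nabla X$. Now
$$
2|\nabla^sX|^2=|\nabla X|^2+(\Div X)^2-2\det\nabla X,
$$
and $\det\nabla X$ has zero integral over a period, as in \cite{CGI}. So $t_i-t_j$ is controlled, and therefore so is $m_i-m_j$. Finally,
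$$
F_i^-=E_bm_i+\tfrac12(E_a-E_b)(m_i-m_j)+\tfrac12(Y_e+Y_e'),
$$
with a similar formula for $F_j^-$. Since $E_bf=B_0$, the family $F^-_{i,e}-\frac1{\sqrt3}(t_i\cdot\tau)B_0$ is controlled. Hence $W_i+t_i\cdot\nabla u_i$ is controlled, and Theorem \ref{T1} is proved.

\section{The spectrum of the partition Laplacian}\label{S4}

We prove Theorem \ref{T2}. For any periodic family $W$, Green's formula gives
\begin{equation}\label{green}
Q(\bu,W)=-\sum_{e=ij}\int_e(W_i+W_j)|\nabla u_i| .
\end{equation}
So $\bu$ is in the kernel of $Q$ on sections. By odd reflection, $\bu$ is a smooth solution of the Helmholtz equation away from the vertices. Hence so is $t\cdot\nabla\bu$, which is also in the kernel by \eqref{corner} and density.

Let $\mathcal V$ be the space of sections with $\int_{H_i}W_iu_i=0$ for all $i$, and let $\mathcal U$ be the $N$-dimensional space of sections $(c_iu_i)$. By Theorem \ref{T1}, $Q\ge0$ on $\mathcal V$, with equality only for the translations $t\cdot\nabla\bu$. Thus $Q\ge0$ on $\mathcal V\oplus\bR\bu$, which has codimension $N-1$, and $\mu_N\ge\lambda$. On the other hand, $Q$ vanishes on the $(N+2)$-dimensional space spanned by $\mathcal U$ and the translations. So $\mu_{N+2}\le\lambda$.

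It remains to see that the kernel of $Q$ has dimension three. Let $W$ be in the kernel, and write $W=W'+U$ with $W'\in\mathcal V$ and $U=(c_iu_i)$. Then $Q(W')=Q(W-U)=0$, so $W'$ is a translation and $U$ is in the kernel. Testing with sections supported near an edge gives $c_i=c_j$ for adjacent cells. Hence $U\in\bR\bu$.

Finally, the line bundle is trivial over a simply connected open set $D_i$ containing no vertex. So the first eigenfunction of $D_i$ defines a section with Rayleigh quotient $\lambda_1(D_i)$. These $N$ sections live on disjoint sets, and the min-max principle gives $\max_i\lambda_1(D_i)\ge\mu_N=\lambda$.

\section{The energy of a slightly deformed honeycomb}\label{S5}

Theorem \ref{T1} controls the differences $t_i-t_j$, but not the displacements $t_i$ themselves. To obtain a nonlinear estimate which is uniform in $N$, we absorb the displacements into a deformation of the plane.

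Let $X$ be a smooth vector field whose gradient is small and $\Gamma$-periodic. Set $\Psi:=\id+X$ and
$$
B:=\det(\nabla\Psi)\,(\nabla\Psi)^{-1}(\nabla\Psi)^{-T}=I+B_1+B_2+O(|\nabla X|^3).
$$
Here $B_1=(\Div X)I-\nabla X-\nabla X^T$, and $B_2$ is quadratic in $\nabla X$. For a periodic family $w$, not necessarily a section, define
$$
\cJ(w,X):=\sum_i\int_{H_i}\Big(B\nabla(u_i+w_i)\cdot\nabla(u_i+w_i)-\lambda(u_i+w_i)^2\det\nabla\Psi\Big).
$$
Since $u$ and $\nabla u$ are bounded,
\begin{multline}\label{taylor}
\cJ(w,X)=2Q(\bu,w)+\cL(X)+\cQ(w,X)\\
+O\Big(\|\nabla X\|_{L^\infty}\Big(\|w\|^2+\sum_i\int_{H_i}|\nabla X|^2\Big)\Big),
\end{multline}
where
$$
\cL(X):=\sum_i\int_{H_i}\big(B_1\nabla u_i\cdot\nabla u_i-\lambda u_i^2\Div X\big)
$$
and
\begin{multline*}
\cQ(w,X):=Q(w)+2\sum_i\int_{H_i}\big(B_1\nabla u_i\cdot\nabla w_i-\lambda u_iw_i\Div X\big)\\
+\sum_i\int_{H_i}\big(B_2\nabla u_i\cdot\nabla u_i-\lambda u_i^2\det\nabla X\big).
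\end{multline*}
The linear form $\cL$ and the quadratic form $\cQ$ make sense without any smallness of $\nabla X$. The next lemma says that $\cL$ is a null Lagrangian, and identifies $\cQ$.

\begin{lem}\label{Lnull}
If $X(x)-Ex$ is periodic for some matrix $E$, then $\cL(X)=-N\lambda\operatorname{trace}E$. If $X$ is periodic and $w$ is a section, then
$$
\cQ(w,X)=Q(w-X\cdot\nabla\bu).
$$
\end{lem}

\begin{proof}
Assume first that $X$ is periodic and vanishes near the vertices. Let $W$ be a section. For small $s$, the composition of a section with $\id+sX$ is again a section, defined through its local representatives. Write
$$
(\bu+sW)\circ(\id+sX)=\bu+sw_s .
$$
Since $\bu$ is smooth on the support of $X$, we have $w_s\to W+X\cdot\nabla\bu$ in $H^1$ as $s\to0$. By a change of variables and \eqref{green},
$$
\cJ(sw_s,sX)=Q(\bu+sW)=s^2Q(W).
$$
By \eqref{taylor}, the left hand side is $s\cL(X)+s^2\cQ(w_s,X)+O(s^3)$. Hence $\cL(X)=0$ and $\cQ(W+X\cdot\nabla\bu,X)=Q(W)$.

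For a general periodic $X$, multiply $X$ by a cutoff that vanishes within distance $r$ of the vertices, equals $1$ beyond distance $2r$, and has gradient $O(1/r)$. By \eqref{corner}, both identities pass to the limit $r\to0$. Finally, $\int_H\nabla u\otimes\nabla u=\frac\lambda2I$ by symmetry, which gives $\cL(X)=-N\lambda\operatorname{trace}E$ when $X(x)=Ex$.
\end{proof}

Let $\beta$ be a mollification of the indicator function of $H$ at scale $1/4$. Then $\sum_{x_i\in\Lambda}\beta(\cdot-x_i)=1$, and $\beta=1$ on the disk $B(0,\frac12)$. To a family $t=(t_i)$ with periodic differences we associate
$$
X_t:=\sum_{x_i\in\Lambda}t_i\,\beta(\cdot-x_i),\qquad\|t\|_*^2:=\sum_{e=ij}|t_i-t_j|^2 .
$$
Observe that $X_t=t_i$ on $B(x_i,\frac12)$, and that
\begin{equation}\label{Xt}
\sum_i\|\nabla X_t\|_{L^\infty(H_i)}^2\le C\|t\|_*^2 .
\end{equation}
Fix also a nonzero radial function $\chi\ge0$ in $C_c^\infty(B(0,\frac12))$. By symmetry,
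\begin{equation}\label{chi}
\int u\nabla\chi=0,\qquad\int\nabla\chi\otimes\nabla u=\kappa I,\qquad\kappa:=\tfrac\lambda2\int\chi u>0 .
\end{equation}
Set
$$
\alpha_i(w,t):=\int_{H_i}\big(u_iw_i+\tfrac12u_i^2\Div X_t\big),\qquad\omega_i(w):=\int_{H_i}w_i\,\nabla\chi(\cdot-x_i).
$$

\begin{prop}\label{Pcoer}
Let $w$ be a section, and assume that $t_i-Ex_i$ is periodic for some matrix $E$ of rank at most one. Then
$$
\cQ(w,X_t)+C\sum_i\big(\alpha_i(w,t)^2+|\omega_i(w)|^2\big)\ge c\big(\|w\|^2+\|t\|_*^2\big).
$$
\end{prop}

\begin{proof}
Suppose first that $E=0$, and set $W:=w-X_t\cdot\nabla\bu$. Then $Q(W)=\cQ(w,X_t)$, and $\int_{H_i}W_iu_i=\alpha_i$ by integration by parts. Theorem \ref{T1} provides vectors $s_i$ such that the families
$$
\widetilde W_i:=w_i-(X_t-s_i)\cdot\nabla u_i\qquad\hbox{and}\qquad s_i-s_j
$$
are controlled by the left hand side. By \eqref{chi}, $\omega_i(\widetilde W)=\omega_i(w)-\kappa(t_i-s_i)$. So $t_i-s_i$ is controlled, and therefore so is $t_i-t_j$. By \eqref{Xt} and since $u\in H^2(H)$, the family $w_i$ is controlled as well.

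Now let $E=a\otimes n$, and write $t_i=(n\cdot x_i)a+\tilde t_i$. We reduce to the previous case by a slow modulation. Fix $0\not\equiv\varrho\in C_c^\infty(\bR^2)$, and for large $L$ set
$$
\vartheta_L(x):=\varrho(x/L^2)\cos(n\cdot x/L),\qquad w^L:=\vartheta_Lw,
$$
$$
t^L_i:=\varrho(x_i/L^2)\,L\sin(n\cdot x_i/L)\,a+\vartheta_L(x_i)\tilde t_i .
$$
These families are supported on $O(L^4)$ cells. They can be extended periodically with a very large period, and $w^L$ is a section, so the inequality holds for $(w^L,t^L)$. For adjacent cells,
$$
t_i^L-t_j^L=\vartheta_L(x_i)(t_i-t_j)+O(L^{-1}),\qquad\|w_i^L-\vartheta_L(x_i)w_i\|_{H^1(H_i)}=O(L^{-1}).
$$
Each side of the inequality is a sum over cells of a fixed quadratic expression in $w_i$ and the differences $t_i-t_j$. Up to an error $O(L^3)$, we thus obtain the inequality for $(w,t)$, summed over the whole plane with weights $\vartheta_L(x_i)^2$. The sum of these weights over a coset of $\Gamma$, divided by $L^4$, has a positive limit which does not depend on the coset. Dividing by $L^4$ and letting $L\to\infty$ concludes the proof.
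\end{proof}

\section{Optimality under small perturbations}\label{S6}

In this section we prove Theorem \ref{T3}. We use five small parameters
$$
\delta\gg\sigma\gg\eps\gg\delta_1\gg\eta,
$$
each chosen small enough in terms of the previous ones, and independently of $\Gamma$. We write $o(1)$ for a quantity which is made arbitrarily small by such a choice. Set
$$
J(g):=\int_{\bT}\big(|\nabla g|^2-\lambda g^2\big),\qquad\hbox{so that}\qquad\sum_i\lambda_1(D_i)-N\lambda=\sum_iJ(v_i).
$$

The matrix $A$ is the mean of $\nabla\Phi$, so $|A-I|\le\eta$. Since $\det A=1$, there is a unit vector whose image under $A$ has length one. After rotating $\bT$ by an angle $O(\eta)$, we may assume that $A$ fixes this vector. (This is the rotation $R$ of the theorem; it replaces $\eta$ by $C\eta$.) Then
\begin{equation}\label{shear}
A=I+E,\qquad\operatorname{rank}E\le1,\qquad\operatorname{trace}E=0 .
\end{equation}
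Nonzero vectors of $\Gamma$ have length at least $3$, so disks of radius $1.4$ embed in $\bT$. In particular the embedding $H^1(\bT)\subset L^4(\bT)$ has a uniform constant, and
\begin{equation}\label{sob}
\int_Ug^2\le C|U|^{1/2}\|g\|^2_{H^1(\bT)}\qquad\hbox{for measurable }U\subset\bT .
\end{equation}
Set $K_i:=\Phi(H_i)$ and $z_i:=\Phi(x_i)$. The set $K_i$ is within Hausdorff distance $C\eta$ of $z_i+H$.

\smallskip
\noindent
{\it Step 1: Localization of the eigenfunctions.}

Call the cell $i$ \emph{bad} if $J(v_i)>\eps$, and \emph{good} otherwise. Let $N_b$ be the number of bad cells. For a good cell, $v_i$ is bounded in $H^1$, and $\int_{\bT\setminus K_i}v_i^2\le C\eta^{1/2}$ by (c) and \eqref{sob}. Any weak limit of the functions $v_i(z_i+\cdot)$ as $\eps,\eta\to0$ is therefore a nonnegative normalized element of $H^1_0(H)$ with Dirichlet energy at most $\lambda$. It must be $u$. Hence
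\begin{equation}\label{close}
\|v_i-u(\cdot-z_i)\|_{L^2(\bT)}\le\sigma\qquad\hbox{for good }i .
\end{equation}

For a good cell, let $r_i=\delta_1$ if it has a bad neighbor, and $r_i=\delta$ otherwise. Choose $\phi_i$ with values in $[0,\frac\pi2]$, equal to $0$ within distance $r_i/2$ of $K_i$ and to $\frac\pi2$ beyond distance $r_i$, with $|\nabla\phi_i|\le C/r_i$. Set
$$
g_i:=v_i\cos\phi_i,\qquad\hat v_i:=v_i\sin\phi_i,\qquad U_i:=\{x\in D_i:\Dist(x,K_i)\ge r_i/2\}.
$$
The usual localization formula reads
$$
J(v_i)=J(g_i)+J(\hat v_i)-\int|\nabla\phi_i|^2(g_i^2+\hat v_i^2).
$$
Since $\hat v_i=0$ outside $U_i$ and $|U_i|\le\eta$, we deduce from \eqref{sob} that
\begin{equation}\label{ims}
J(v_i)\ge J(g_i)+\tfrac12\|\hat v_i\|_{H^1}^2-Cr_i^{-2}\int_{U_i}g_i^2 .
\end{equation}
If $r_i=\delta_1$, the last term is at most $C\delta_1^{-2}\eta^{1/2}$, and there are at most $6N_b$ such cells.

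For a bad cell, let $g_i$ be the positive normalized first eigenfunction of $z_i+(1-2\delta_1)H$. Then $J(g_i)\le C\delta_1$, while $J(v_i)>\eps$. Summing over all cells gives
\begin{equation}\label{step1}
\sum_iJ(v_i)\ge\sum_iJ(g_i)+\cR-C\delta^{-2}\sum_{r_i=\delta}\int_{U_i}g_i^2,
\end{equation}
where
$$
\cR:=\tfrac\eps2N_b+\tfrac12\sum_{i\ \rm good}\|\hat v_i\|^2_{H^1}.
$$

The new functions are nonnegative, and $g_ig_k=0$ for $i\ne k$. Each $g_i$ is supported within distance $\delta$ of $K_i$, and $\|g_i-u(\cdot-z_i)\|_{L^2}\le2\sigma$. For bad cells $\|g_i\|_{L^2}=1$, and for good cells $1-\|g_i\|_{L^2}^2=\|\hat v_i\|_{L^2}^2\le C\eta^{1/2}$. Therefore
\begin{equation}\label{mass}
\sum_i\big(1-\|g_i\|^2_{L^2}\big)^2\le o(1)\cR .
\end{equation}
We lift each $g_i$ to the plane, near $z_i$, and obtain a periodic family indexed by $\Lambda$.

\smallskip
\noindent
{\it Step 2: Choice of the deformation.}

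The map $y\mapsto\int g_i(y+x)\nabla\chi(x)\,dx$ is $C\sigma$-close in $C^1$ to the same map with $u(\cdot-z_i)$ in place of $g_i$. By \eqref{chi}, the latter vanishes at $z_i$ with derivative $\kappa I$. Hence there is $y_i$ such that
\begin{equation}\label{center}
|y_i-z_i|\le C\sigma,\qquad\int g_i(y_i+x)\nabla\chi(x)\,dx=0 .
\end{equation}
We choose these points compatibly with the periodicity. Set $t_i:=y_i-x_i$, $X:=X_t$ and $\Psi:=\id+X$. Then $t_i-Ex_i$ is periodic, and by (b)
$$
\|\nabla X\|_{L^\infty}+\|\Psi-\Phi\|_{L^\infty}\le C\sigma .
$$
The function $\tilde g_i:=g_i\circ\Psi$ is supported within distance $2\delta$ of $H_i$. As in \cite{CTV}, we combine the phases with signs, and set
$$
w_i:=\tilde g_i-\sum_{k\ne i}\tilde g_k-u_i\quad\hbox{on }H_i,\qquad\cN:=\|w\|^2+\|t\|_*^2 .
$$
Then $\|w_i\|_{L^2(H_i)}\le C\sigma$, and $\omega_i(w)=0$ by \eqref{center} and \eqref{chi}. Since the phases are nonnegative and segregated,
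\begin{equation}\label{foreign}
\sum_{k\neq i}\tilde g_k\le|w_i|\quad\hbox{on }H_i .
\end{equation}
If $r_i=\delta$, the set $\Psi^{-1}(U_i)$ lies outside $H_i$ and has measure at most $2\eta$. By \eqref{foreign} and the Sobolev inequality on $H$, the last term in \eqref{step1} is then at most $C\delta^{-2}\eta^{1/2}\|w\|^2=o(1)\cN$.

By segregation and a change of variables, $\sum_iJ(g_i)=\cJ(w,X)$. On the edge $e=ij$ we have
\begin{equation}\label{mismatch}
w_i+w_j=-2\sum_{k\ne i,j}\tilde g_k\le0,
\end{equation}
so $Q(\bu,w)\ge0$ by \eqref{green}. Moreover $\cL(X)=0$ by Lemma \ref{Lnull} and \eqref{shear}. Thus \eqref{taylor}, \eqref{Xt} and \eqref{step1} give
\begin{equation}\label{step2}
\sum_iJ(v_i)\ge\cQ(w,X)+\cR-o(1)\cN .
\end{equation}

\smallskip
\noindent
{\it Step 3: Removing the vertices.}

By \eqref{mismatch}, $w$ satisfies the condition defining sections wherever $\rho>2\delta$, where $\rho$ is the distance to the set of vertices. Let $\phi$ equal $\frac\pi2$ for $\rho\le3\delta$ and $0$ for $\rho\ge1/|\log\delta|$, and let it be an affine function of $\log|\log\rho|$ in between. Then $|\nabla\phi|\le o(1)/(\rho|\log\rho|)$. Hardy's inequality
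$$
\int_{H\cap\{\rho<1/2\}}\frac{F^2}{\rho^2\log^2\rho}\le C\|F\|_{H^1(H)}^2
$$
yields $\sum_i\int_{H_i}|\nabla\phi|^2w_i^2\le o(1)\|w\|^2$. Set
$$
\bar w:=w\cos\phi,\qquad\hat w:=w\sin\phi .
$$
Then $\bar w$ is a section, and $\omega_i(\bar w)=0$. The families $\hat w$ and $w-\bar w$ have norm at most $C\|w\|$, and they are supported in a set of measure $o(1)$ in each cell. So their $L^2$ norms are $o(1)\|w\|$. By \eqref{Xt}, the contribution of $w-\bar w$ to the mixed term of $\cQ$ is $o(1)\cN$. The localization formula now gives
\begin{equation}\label{step3}
\cQ(w,X)\ge\cQ(\bar w,X)+\|\hat w\|^2-o(1)\cN,\qquad\|w\|^2\le\|\bar w\|^2+\|\hat w\|^2 .
\end{equation}

\smallskip
\noindent
{\it Step 4: Conclusion.}

It remains to use the normalization of the eigenfunctions. We have $\|g_i\|^2_{L^2}=\int\tilde g_i^2\det\nabla\Psi$. By \eqref{foreign}, this differs from $\int_{H_i}(u_i+w_i)^2\det\nabla\Psi$ by at most $C\sum_k\|w_k\|_{L^2}^2$, where $k$ runs over $i$ and its neighbors. Hence
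$$
\big|\,\|g_i\|^2_{L^2}-1-2\alpha_i(w,t)\big|\le C\sum_k\|w_k\|^2_{L^2}+C\|\nabla X\|^2_{L^\infty(H_i)} .
$$
The right hand side is at most $C\sigma^2$, and its sum over $i$ is at most $C\cN$. Together with \eqref{mass} and the $L^2$ bound on $w-\bar w$, this shows that
$$
\sum_i\alpha_i(\bar w,t)^2\le o(1)(\cN+\cR).
$$
By \eqref{shear}, Proposition \ref{Pcoer} applies to $(\bar w,t)$. Combining it with \eqref{step2} and \eqref{step3}, we obtain
$$
\sum_i\lambda_1(D_i)-N\lambda\ge c\,\cN+\cR-o(1)(\cN+\cR)\ge\tfrac c2\,\cN+\tfrac12\cR
$$
once the parameters are fixed.

Finally, $\|t\|_*^2=\sum_{e=ij}|y_i-y_j-(x_i-x_j)|^2$. For a good cell, we have $|v_i-g_i|\le\hat v_i$. By \eqref{foreign} and the Lipschitz continuity of $u$,
$$
\|g_i-u(\cdot-y_i)\|_{L^2}\le C\sum_k\big(\|w_k\|_{L^2}+\|\nabla X\|_{L^\infty(H_k)}\big),
$$
where $k$ runs again over $i$ and its neighbors. For a bad cell, $\|v_i-u(\cdot-y_i)\|_{L^2}\le2$. Therefore $\sum_i\|v_i-u(\cdot-y_i)\|^2_{L^2}\le C\cN+C\eps^{-1}\cR$. Since $\eps$ is now an absolute constant, Theorem \ref{T3} follows.

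\end{document}
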